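\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\kk{{\mathbf k}}
\def\KR{{\rm K}}
\def\LR{{\rm L}}
\def\link{{\rm lk}}
\def\vrt{{\rm vert}}
\def\Hom{{\rm Hom}}
\def\sm{\smallsetminus}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Monotonicity and lower bounds for cubical $h$-vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Athanasiadis proved that the short cubical $h$-vector of a Buchsbaum cubical complex increases under locally quasi-geometric subdivision. We show that it increases under every cubical subdivision. The main step is a proof of the corresponding conjecture of Kalai and Stanley for simplicial complexes. For the long cubical $h$-vector, Adin's questions on nonnegativity (in characteristic two) and unimodality are answered affirmatively for classes of complexes which include all subcomplexes of cubes, and Jockusch's lower bound conjecture is proved for all cubical spheres of dimension at least three. Two questions on the unimodality of cubical local $h$-vectors are answered in the negative.
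\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Kalai and Stanley conjectured that no entry of the $h$-vector of a Cohen--Macaulay simplicial complex can decrease when the complex is subdivided \cite[Conjecture 4.11]{Sta92}. Stanley proved this for quasi-geometric subdivisions, by writing the change in the $h$-vector in terms of local $h$-vectors and showing that these are nonnegative. For other subdivisions, local $h$-vectors can have negative entries. The general case is listed among the main open problems of the survey \cite[Question 2.13]{Ath16} and, to our knowledge, has remained open; see \cite{JMS19, LS25} for later work on local $h$-vectors.

A cubical theory was developed by Athanasiadis \cite{Ath12}, based on the short and long cubical $h$-vectors $h^{(sc)}$ and $h^{(c)}$ of Adin \cite{Ad96}. It shows that short cubical local $h$-vectors are nonnegative for locally quasi-geometric subdivisions and deduces that
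\begin{equation} \label{eq:main}
h^{(sc)}(\KR',x) \ \ge \ h^{(sc)}(\KR,x)
\end{equation}
for every such subdivision $\KR'$ of a Buchsbaum cubical complex $\KR$ \cite[Corollary 4.6]{Ath12}. Question 4.7 of that paper asks whether the condition on the subdivision is needed.

We prove that it is not: the inequality (\ref{eq:main}) holds for every cubical subdivision (Theorem \ref{thm:cubmono}). This is derived from a simplicial statement (Theorem \ref{thm:simmono}) which contains the conjecture of Kalai and Stanley. The proof makes no use of local $h$-vectors. Instead, each entry of the $h$-vector is expressed as the rank of a bilinear pairing, and the pairing of the subdivision is degenerated to that of the original complex.

The natural strengthening of (\ref{eq:main}) is the same inequality for the long cubical $h$-vector \cite[Question 6.10]{Ath12}. Already for subdivisions of a single cube, it leads to Adin's question whether $h^{(c)}$ is nonnegative for Cohen--Macaulay cubical complexes. This was known for shellable complexes \cite{Ad96} and for certain entries \cite{Ath12c}. Adin also asked whether $h^{(c)}$ is unimodal for cubical polytopes. This is the cubical generalized lower bound conjecture \cite{BBC97, AKN19}, known in low dimensions and for special families \cite{Kle11}. Its first open inequality $h^{(c)}_1 \le h^{(c)}_2$ is the lower bound conjecture of Jockusch \cite{Joc93}.

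We prove nonnegativity for all complexes which are Cohen--Macaulay in characteristic two and in which no hyperplane crosses itself (Theorem \ref{thm:nonn}). We prove unimodality for all spheres in which no hyperplane meets a vertex twice (Theorem \ref{thm:unimodal}). Both conditions on hyperplanes hold for every subcomplex of a cube. Jockusch's conjecture is proved with no condition on hyperplanes (Theorem \ref{thm:lbt}). We do not settle the general case of \cite[Question 6.10]{Ath12}, or of either of Adin's questions.

Section \ref{sec:back} fixes notation and states the results we quote. The monotonicity theorems are presented in Section \ref{sec:mono} and the main proof is given in Section \ref{sec:proof}. Sections \ref{sec:long} and \ref{sec:lbt} treat the long cubical $h$-vector. Section \ref{sec:local} returns to local $h$-vectors. It answers Questions 4.4 and 6.9 of \cite{Ath12} negatively and shows that the answer to Question 6.8 becomes negative if rational homology balls are allowed.

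\section{Face enumeration and subdivisions}
\label{sec:back}

This section collects definitions and known results. Undefined terms can be found in \cite{Ath12, StaCCA}. All complexes are finite, $\kk$ is a field, $\FF$ is an extension of $\kk$, and inequalities between polynomials are coefficientwise.

\subsection{Simplicial complexes}
Let $\Delta$ be a simplicial complex of dimension $d-1$, with $h$-polynomial
$$ h(\Delta,x) \ = \ \sum_{j=0}^d h_j(\Delta)\,x^j \ = \ \sum_{F \in \Delta} x^{|F|}(1-x)^{d-|F|}. $$
It is \emph{Cohen--Macaulay} over $\kk$ if the reduced homology of $\link_\Delta(F)$ over $\kk$ vanishes below the top dimension for every $F \in \Delta$. It is \emph{Buchsbaum} if it is pure and this holds for every nonempty $F$. For pure $\Delta$, faces with $d$ and $d-1$ elements are called facets and ridges.

Attach a vector $a_u \in \FF^d$ to each vertex $u$ and consider the linear forms $\theta_i = \sum_u a_{u,i}\,x_u$ in the face ring $\FF[\Delta]$. They form a linear system of parameters if the vectors attached to each face are linearly independent. Then $\FF[\Delta]$ is a finitely generated graded module over $S = \FF[\theta_1,\dots,\theta_d]$, with Hilbert series $h(\Delta,x)/(1-x)^d$. If $\Delta$ is Cohen--Macaulay, this module is free and has $h_j(\Delta)$ basis elements of degree $j$.

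If $\Delta$ is Buchsbaum, then $\FF[\Delta]$ is a Buchsbaum module whose $i$th local cohomology, for $i<d$, lies in degree zero and has dimension equal to the reduced Betti number $\beta_{i-1}(\Delta)$ \cite[Section II.8]{StaCCA}. The graded form of Goto's structure theorem \cite{Go87} then gives
\begin{equation} \label{eq:goto}
\FF[\Delta] \ \cong \ (\text{a free module}) \ \oplus \ \bigoplus_{i=1}^{d-1} E_i^{\,\oplus \beta_{i-1}(\Delta)}
\end{equation}
as graded $S$-modules. Here $E_i$ is the $i$th syzygy module of the residue field of $S$, and it has no free summand. The decomposition (\ref{eq:goto}) is needed only to pass from the Cohen--Macaulay case to the Buchsbaum case.

We also use two theorems about a homology sphere $\Delta$ of dimension $d-1$.

\begin{theorem}[\cite{PP20, APP21, KX23}] \label{thm:lef}
Suppose that $\kk$ has characteristic two and that the coefficients of the linear forms $\theta_1,\dots,\theta_d,\omega \in \FF[\Delta]$ are algebraically independent over $\kk$. Then multiplication by $\omega$ is injective on the degree $j$ part of $\FF[\Delta]/(\theta_1,\dots,\theta_d)$ for $j<d/2$.
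\end{theorem}

\begin{theorem}[\cite{Glu75, Kal87}] \label{thm:rigid}
Suppose that $d \ge 3$ and place the vertices $w$ of $\Delta$ at generic points $q_w \in \RR^d$. If vectors $p_w \in \RR^d$ satisfy $\langle p_w - p_{w'}, q_w - q_{w'} \rangle = 0$ for all edges $\{w,w'\}$, then $p_w = Bq_w + c$ for a skew-symmetric matrix $B$ and a vector $c$.
\end{theorem}

\subsection{Cubical complexes}
As in \cite{Ath12}, a cubical complex $\KR$ is a finite meet-semilattice whose lower intervals are face lattices of cubes. We write $f_i$ for its number of $i$-dimensional faces and $d$ for its dimension. Links of nonempty faces are simplicial complexes. We call $\KR$ Buchsbaum if it is pure and its vertex links are Cohen--Macaulay, and Cohen--Macaulay if, moreover, $\widetilde{H}_i(\KR;\kk)=0$ for $i<d$. For pure $\KR$, the short cubical $h$-polynomial satisfies \cite[Theorem 9]{Ad96}
\begin{equation} \label{eq:hetyei}
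h^{(sc)}(\KR,x) \ = \ \sum_{i=0}^d f_i\,(2x)^i(1-x)^{d-i} \ = \sum_{v \in \vrt(\KR)} h(\link_\KR(v),x).
\end{equation}
The long cubical $h$-vector is determined by
\begin{equation} \label{eq:long}
h^{(c)}_0 = 2^d, \qquad h^{(c)}_i + h^{(c)}_{i+1} = h^{(sc)}_i \quad (0 \le i \le d).
\end{equation}
In particular,
\begin{equation} \label{eq:entries}
h^{(c)}_1 = f_0 - 2^d, \qquad h^{(c)}_2 = 2f_1 - (d+1)f_0 + 2^d, \qquad h^{(c)}_{d+1} = (-2)^d\,\widetilde{\chi}(\KR).
\end{equation}
For homology spheres one has $h^{(c)}_i = h^{(c)}_{d+1-i}$ \cite{Ad96}.

\subsection{Subdivisions}
A \emph{cubical subdivision} of $\KR$ is a cubical complex $\KR'$ in which every nonempty face $G$ is assigned a nonempty face $\sigma(G)$ of $\KR$, its \emph{carrier}. For each nonempty $F \in \KR$, the faces with carrier contained in $F$ must form (with the empty face) a subcomplex $\KR'_F$ homeomorphic to a ball of dimension $\dim(F)$, whose interior faces are those with carrier $F$. Topological subdivisions of simplicial complexes are defined in the same way.

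The map $\sigma$ is order preserving. Extending homeomorphisms from boundary spheres to balls, one face at a time, produces a homeomorphism $\KR' \to \KR$ which takes each $\KR'_F$ onto $F$.

A subdivision $\Gamma$ of a $d$-dimensional cube $C$ is \emph{locally quasi-geometric} if, for every face $G \in \Gamma$ and vertex $v$ of $G$, no face of $C$ of dimension less than $\dim(G)$ contains the carriers of all edges of $G$ through $v$. The short and long cubical local $h$-polynomials of $\Gamma$ are given, for $d \ge 1$, by
\begin{equation} \label{eq:local}
\ell_C(\Gamma,x) \ = \sum_{\varnothing \ne F \le C} (-1)^{d-\dim(F)}\,h^{(sc)}(\Gamma_F,x), \qquad \LR_C(\Gamma,x) \ = \ \frac{x\,\ell_C(\Gamma,x)}{1+x}.
\end{equation}
Both vanish for the trivial subdivision.

\section{Monotonicity of short cubical $h$-vectors}
\label{sec:mono}

This section states the two monotonicity theorems and deduces the cubical one from the simplicial one. The proof of the latter occupies Section \ref{sec:proof}.

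\begin{theorem} \label{thm:cubmono}
Let $\KR$ be a pure cubical complex in which the link of every face of positive dimension is Cohen--Macaulay over $\kk$ (for instance, a Buchsbaum complex). Then $h^{(sc)}(\KR',x) \ge h^{(sc)}(\KR,x)$ for every cubical subdivision $\KR'$ of $\KR$.
\end{theorem}

The simplicial statement requires less than a subdivision.

\begin{theorem} \label{thm:simmono}
Let $\Delta$ and $\Delta'$ be simplicial complexes of dimension $d-1$, both Buchsbaum over $\kk$. Suppose there is an order preserving map $\sigma: \Delta' \to \Delta$ such that $\sigma^{-1}(\varnothing) = \{\varnothing\}$ and the subcomplex $\Delta'_F = \sigma^{-1}(2^F)$ is acyclic over $\kk$ for every nonempty $F \in \Delta$. Then $h(\Delta',x) \ge h(\Delta,x)$.
\end{theorem}

Since the Buchsbaum property is topological, we obtain \cite[Conjecture 4.11]{Sta92}, in the form asked for in \cite[Question 2.13]{Ath16} for topological subdivisions.

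\begin{corollary} \label{cor:KS}
We have $h(\Delta',x) \ge h(\Delta,x)$ for every topological subdivision $\Delta'$ of a Cohen--Macaulay, or Buchsbaum, simplicial complex $\Delta$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:cubmono}]
Let $d = \dim(\KR) \ge 1$ and identify the spaces of $\KR'$ and $\KR$ as in Section \ref{sec:back}. Both complexes are pure, and every vertex of $\KR$ is a vertex of $\KR'$. The hypothesis says that local homology vanishes in degrees less than $d$ at every point which is not a vertex of $\KR$. Hence the link in $\KR'$ of any face other than a vertex of $\KR$ is Cohen--Macaulay. In particular, the new vertices contribute nonnegative polynomials to the sum (\ref{eq:hetyei}) for $\KR'$.

Now let $v$ be a vertex of $\KR$. The complexes $\Delta = \link_\KR(v)$ and $\Delta' = \link_{\KR'}(v)$ are Buchsbaum of dimension $d-1$. Taking carriers of the faces which contain $v$ defines an order preserving map $\Delta' \to \Delta$, under which only the empty face is sent to the empty face. Let $F$ be a face of $\KR$ which properly contains $v$. The inverse image of the corresponding simplex of $\Delta$ is the link of $v$ in $\KR'_F$. This link is acyclic, because $v$ lies on the boundary of the ball $\KR'_F$. Theorem \ref{thm:simmono} gives $h(\Delta',x) \ge h(\Delta,x)$, and the result follows from (\ref{eq:hetyei}).
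\end{proof}

\begin{remark} \label{rem:divide}
By (\ref{eq:long}) and (\ref{eq:entries}), Theorem \ref{thm:cubmono} can be written as
$$ (1+x)\left( h^{(c)}(\KR',x) - h^{(c)}(\KR,x) \right) \ \ge \ 0. $$
Thus \cite[Question 6.10]{Ath12} asks whether the factor $1+x$ can be removed. \qed
\end{remark}

\section{Monotonicity of simplicial $h$-vectors}
\label{sec:proof}

This section proves Theorem \ref{thm:simmono}. The pairing we use combines Brion's formula \cite{Bri97}, which is also the starting point of \cite{KX23}, with the description of the canonical module of a face ring by local cycles \cite{Gr84}. We prove what is needed. The degeneration is modeled on Whiteley's vertex splitting argument \cite{Whi90}.

\subsection{A pairing}
Let $\Sigma$ be a pure simplicial complex of dimension $d-1 \ge 0$. Choose vectors $a_u \in \FF^d$ whose coordinates are algebraically independent over $\kk$. Orient all faces and let $[G:R]$ denote the incidence numbers of the augmented chain complex. For $F \in \Sigma$ we write $\FF[F] = \FF[x_u : u \in F]$ and $x_F = \prod_{u \in F} x_u$. The restriction $f|_F \in \FF[F]$ of a polynomial $f$ is obtained by setting the other variables equal to zero.

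For each facet $G$, restriction is an isomorphism $S \to \FF[G]$, which we use to identify the two rings. The variables of $\FF[G]$ become the linear forms $x^G_u \in S$ determined by
\begin{equation} \label{eq:coords}
\theta \ = \ \sum_{u \in G} x^G_u\,a_u, \qquad \text{where } \theta = (\theta_1,\dots,\theta_d).
\end{equation}
Let $\det(G)$ be the determinant of the vectors $a_u$ for $u \in G$, ordered according to the orientation, and set
$$ e_G \ = \ \det(G) \prod_{u \in G} x^G_u. $$
For a ridge $R$, let $\lambda_R \in S$ be the determinant of $\theta$ followed by the vectors $a_u$ for $u \in R$. The linear form $\lambda_R$ generates the kernel of the restriction $S \to \FF[R]$, and different ridges give nonproportional forms. By (\ref{eq:coords}),
\begin{equation} \label{eq:lambda}
\lambda_R \ = \ [G:R]\,\det(G)\,x^G_u \qquad \text{if } G = R \cup \{u\}.
\end{equation}

Let $\Omega(\Sigma)$ be the graded $\FF[\Sigma]$-module of all families $\eta = (\eta_G)$, with $\eta_G \in \FF[G]$ for each facet $G$, such that
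\begin{equation} \label{eq:cycle}
\sum_{G \supset R} \, [G:R]\ \eta_G|_R \ = \ 0 \qquad \text{for every ridge } R.
\end{equation}
For such a family we define the rational function $\int \eta = \sum_G \eta_G / e_G$.

\begin{lemma} \label{lem:dual}
We have $\int \eta \in S$ for every $\eta \in \Omega(\Sigma)$. Every $S$-linear map $\varphi: \FF[\Sigma] \to S$ of degree $-j$ has the form $\varphi(f) = \int f\eta$ for some $\eta \in \Omega(\Sigma)_{d-j}$.
\end{lemma}

\begin{proof}
By (\ref{eq:lambda}), the only possible poles of $\int \eta$ are simple poles along the forms $\lambda_R$. The terms which involve $\lambda_R$ add up to
$$ \frac{1}{\lambda_R} \ \sum_{G \supset R} \, [G:R]\ \frac{\eta_G}{\prod_{u \in R} x^G_u}. $$
Modulo $\lambda_R$, all denominators in this sum become $x_R$, so the sum vanishes by (\ref{eq:cycle}). Hence there is no pole.

Given $\varphi$, set $\eta_G = \det(G)\,\varphi(x_G)$ and $Q = \prod_G e_G \in S$. For $f \in \FF[\Sigma]$ we have
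$$ Qf \ = \ \sum_G \frac{Q}{e_G}\ f|_G\ \det(G)\,x_G, $$
where $f|_G$ is viewed in $S$, because both sides have the same restriction to every facet. Applying $\varphi$ gives $\varphi(f) = \sum_G f|_G\,\eta_G/e_G$. For $f = x_R$ this reads $\lambda_R\,\varphi(x_R) = \sum_{G \supset R}[G:R]\,\eta_G$, which implies (\ref{eq:cycle}).
\end{proof}

Let $\rho_j(\Sigma)$ be the rank of the pairing
$$ \FF[\Sigma]_j \times \Omega(\Sigma)_{d-j} \to \FF, \qquad (f,\eta) \mapsto \int f\eta. $$

\begin{lemma} \label{lem:rank}
If $\Sigma$ is Cohen--Macaulay, then $\rho_j(\Sigma) = h_j(\Sigma)$. If $\Sigma$ is Buchsbaum, then $h_j(\Sigma) - \rho_j(\Sigma)$ depends only on $d$, $j$ and the Betti numbers of $\Sigma$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:dual}, $\rho_j(\Sigma)$ is the rank of the evaluation pairing $N_j \times \Hom_S(N,S)_{-j} \to \FF$ for $N = \FF[\Sigma]$. This rank is additive on direct sums of graded modules. For a free module, it counts the basis elements of degree $j$. For a module without free summands it is zero, since $\varphi(f) = 1$ would split off $Sf$. This proves the first statement. The second follows by taking Hilbert series in (\ref{eq:goto}).
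\end{proof}

\subsection{A degeneration}
Let $\Delta$, $\Delta'$ and $\sigma$ be as in Theorem \ref{thm:simmono}. For each vertex $w$ of $\Delta'$, choose a vertex $\pi(w)$ of the face $\sigma(\{w\})$. Then $\pi(F') \subseteq \sigma(F')$ for all $F' \in \Delta'$, so $\pi$ is a simplicial map and $\pi(\Delta'_F) \subseteq 2^F$.

Because the complexes $\Delta'_F$ are acyclic, induction on $|F|$ produces a map of augmented chain complexes over $\kk$,
$$ s(F) \ = \sum_{F' \in \Delta'_F} s(F,F')\,F', \qquad s(\varnothing) = \varnothing. $$
We set $s(F,F')=0$ for $F' \notin \Delta'_F$. For nonempty $F$, the chain $\pi_* s(F)$ is a multiple of $F$, and by induction its boundary is $\partial F$. Hence
\begin{equation} \label{eq:section}
\pi_* s(F) \ = \ F \qquad \text{for all } F \in \Delta.
\end{equation}
Moreover, $s\pi_*$ and the identity are both carried by the acyclic carrier $F' \mapsto \Delta'_{\sigma(F')}$, so they are chain homotopic. Thus $\Delta$ and $\Delta'$ have the same Betti numbers.

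Let $\FF$ be generated over $\kk$ by the algebraically independent coordinates of vectors $a_u$ and $b_w$, one for each vertex $u$ of $\Delta$ and $w$ of $\Delta'$. For $\Delta$ we use the vectors $a_u$. For $\Delta'$ we work over $\FF(t)$ and use the vectors
$$ a'_w \ = \ a_{\pi(w)} + t\,b_w, $$
whose coordinates are again algebraically independent over $\kk$. In both cases $\theta_1,\dots,\theta_d$ denote the variables of the ring $S$.

The substitution $x_u \mapsto \sum_{\pi(w)=u} x_w$ defines a ring homomorphism $\pi^*: \FF[\Delta] \to \FF(t)[\Delta']$. For $F' \in \Delta'$, let $X^{F'} = (X^{F'}_u)$ be the family of linear forms $X^{F'}_u = \pi^*(x_u)|_{F'}$. Note that
\begin{equation} \label{eq:support}
s(F,F') \ne 0 \quad \Longrightarrow \quad X^{F'}_u = 0 \ \text{ for all } u \notin F.
\end{equation}
For $\eta \in \Omega(\Delta)$ and each facet $G'$ of $\Delta'$ we define
$$ \widetilde{\eta}_{G'} \ = \ \sum_G s(G,G')\ \eta_G(X^{G'}). $$

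\begin{lemma} \label{lem:limit}
For $\eta \in \Omega(\Delta)$ and $f \in \FF[\Delta]$ we have $\widetilde{\eta} \in \Omega(\Delta')$ and $\pi^*(f)\,\widetilde{\eta} = \widetilde{f\eta}$. As a function of $t$, the integral $\int \widetilde{\eta}$ is regular at $t=0$ and takes the value $\int \eta$ there.
\end{lemma}

\begin{proof}
Let $R'$ be a ridge of $\Delta'$. Using first that $s$ is a chain map and then (\ref{eq:support}), we get
\begin{align*}
\sum_{G' \supset R'} [G':R']\ \widetilde{\eta}_{G'}|_{R'}
&= \sum_G \eta_G(X^{R'}) \sum_{R \subset G} [G:R]\,s(R,R') \\
&= \sum_R s(R,R') \Big( \sum_{G \supset R} [G:R]\ \eta_G|_R \Big)(X^{R'}) \ = \ 0.
\end{align*}
Thus $\widetilde{\eta} \in \Omega(\Delta')$. The identity $\pi^*(f)\,\widetilde{\eta} = \widetilde{f\eta}$ also follows from (\ref{eq:support}).

We now examine the term $\widetilde{\eta}_{G'}/e_{G'}$ of $\int \widetilde{\eta}$ as an element of $\FF(\theta)(t)$. For each $u \in \pi(G')$, pick $w_u \in G'$ with $\pi(w_u) = u$, and let $W$ be the set of the remaining vertices of $G'$. Write $x_w$ for $x^{G'}_w$ and $X_u$ for $X^{G'}_u$, and set $y_w = t x_w$. Equation (\ref{eq:coords}) for $G'$ becomes
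$$ \theta \ = \sum_{u \in \pi(G')} X_u\,a'_{w_u} \ + \ \sum_{w \in W} y_w\,(b_w - b_{w_{\pi(w)}}). $$
The $d$ vectors on the right are regular at $t=0$, where they form a basis of $\FF^d$. This has the following consequences.
\begin{itemize}
\item[(i)] The forms $X_u$ and $y_w$ which appear here are regular at $t=0$, and their values there are linearly independent. In particular, $\widetilde{\eta}_{G'}$ is regular at $t=0$.
\item[(ii)] The determinant $\det(G')$ has order exactly $|W|$ in $t$.
\item[(iii)] The form $x_w = y_w/t$ has order $-1$ for $w \in W$. The form
$$ x_{w_u} \ = \ X_u - t^{-1} \sum_{w \in W,\ \pi(w)=u} y_w $$
has order $-1$ if $u \in \pi(W)$, and order $0$ otherwise.
\end{itemize}
Therefore $e_{G'}$ has order $-|\pi(W)|$, and the term vanishes at $t=0$ whenever $W \ne \varnothing$.

If $W = \varnothing$, then $G = \pi(G')$ is a facet of $\Delta$, and it is the only facet for which $s(G,G')$ can be nonzero. Write $\pi_*(G') = \varepsilon(G')\,G$, with $\varepsilon(G') = \pm 1$. At $t=0$ the term equals $\varepsilon(G')\,s(G,G')\,\eta_G/e_G$. For fixed $G$, the coefficients $\varepsilon(G')\,s(G,G')$ add up to $1$ by (\ref{eq:section}). Summing over $G$ gives $\int \eta$.
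\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simmono}]
Let $m = \rho_j(\Delta)$. Choose $f_1,\dots,f_m \in \FF[\Delta]_j$ and $\eta_1,\dots,\eta_m \in \Omega(\Delta)_{d-j}$ so that $(\int f_p \eta_q)$ is the identity matrix. By Lemma \ref{lem:limit}, the matrix $(\int \pi^*(f_p)\,\widetilde{\eta}_q)$ over $\FF(t)$ specializes to the identity at $t=0$, so it is nonsingular. Hence $\rho_j(\Delta') \ge \rho_j(\Delta)$. The two complexes have the same Betti numbers, so Lemma \ref{lem:rank} gives $h_j(\Delta') \ge h_j(\Delta)$.
\end{proof}

\section{The long cubical $h$-vector}
\label{sec:long}

This section removes the factor $1+x$ of Remark \ref{rem:divide} for a class of subdivisions of the cube. More generally, it treats both of Adin's questions. The idea is to read (\ref{eq:long}) as the exactness of a complex whose terms have dimensions $h^{(sc)}_i$.

Call two edges of a cubical complex equivalent if they are joined by a sequence of edges in which consecutive members are opposite sides of a square. The equivalence classes are called \emph{hyperplanes}. The conditions below are of the kind studied in \cite{HW08}.

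\begin{definition} \label{def:embedded}
A cubical complex has \emph{embedded hyperplanes} if adjacent sides of a square never belong to the same hyperplane. It has \emph{strongly embedded hyperplanes} if distinct edges with a common vertex never belong to the same hyperplane.
\end{definition}

A subcomplex of a cube, of any dimension, has strongly embedded hyperplanes, since equivalent edges are parallel to the same coordinate axis.

\begin{theorem} \label{thm:nonn}
Let $\KR$ be a cubical complex with embedded hyperplanes which is Cohen--Macaulay over a field of characteristic two. Then $h^{(c)}(\KR,x) \ge 0$. In particular, $h^{(c)}(\Gamma,x) \ge h^{(c)}(C,x)$ for every cubical subdivision $\Gamma$ of a cube $C$ which has embedded hyperplanes.
\end{theorem}

\begin{theorem} \label{thm:unimodal}
Let $\KR$ be a cubical homology sphere of dimension $d \ge 2$, over a field of characteristic two, with strongly embedded hyperplanes. Then
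$$ h^{(c)}_0(\KR) \ \le \ h^{(c)}_1(\KR) \ \le \ \cdots \ \le \ h^{(c)}_{\lfloor (d+1)/2 \rfloor}(\KR). $$
\end{theorem}

For the rest of this section, $\kk$ has characteristic two and $\KR$ has embedded hyperplanes. We put a differential on the graded vector space
$$ M \ = \bigoplus_{v \in \vrt(\KR)} \FF[\link_\KR(v)]. $$
The construction is related to the Koszul-type cochain models of moment-angle complexes \cite{BP15}.

The edges of an $r$-dimensional face $F$ lie in exactly $r$ hyperplanes, which form a set $c(F)$. For $H \in c(F)$, let $\tau_H$ be the involution of $\vrt(F)$ which exchanges the endpoints of every edge of $F$ in $H$. Let $M_F$ be the space of functions from $\vrt(F)$ to the polynomial ring $\FF[y_H : H \in c(F)]$. For $F \le G$, define $M_G \to M_F$ by restricting functions and setting $y_H = 0$ for $H \notin c(F)$.

An element of a face ring is the same as a compatible family of polynomials on the faces. Hence $M$ is the space of compatible families $(m_F)$, with $m_F \in M_F$. The operators
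$$ D_F \ = \sum_{H \in c(F)} y_H\,(1+\tau_H) $$
commute with the restriction maps. They square to zero, because the $\tau_H$ are commuting involutions and the characteristic is two. They therefore define a differential $D$ of degree one on $M$.

Multiplication by $y_H$, taken to be zero on $M_F$ when $H \notin c(F)$, commutes with $D$. On the summand $\FF[\link_\KR(v)]$, it is multiplication by the sum of the variables of those edges through $v$ which belong to $H$.

\begin{proposition} \label{prop:cohom}
We have $H^i(M,D) \cong H^i(\KR;\FF)$ for all $i$.
\end{proposition}

\begin{proof}
For a nonempty face $F$, set $y^F = \prod_{H \in c(F)} y_H$. Define $u_F \in M$ as follows. On a face $G \ge F$, it is $y^F$ times the indicator function of $\vrt(F)$, and on all other faces it is zero. Applying $D_G$ for each $G$ shows that $Du_F$ is the sum of the $u_{F'}$ over the faces $F'$ which cover $F$. So the $u_F$ span a copy of the cellular cochain complex of $\KR$.

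Filter $M$ by the subcomplexes of families which vanish on all faces of dimension less than $r$. The $r$th quotient is the direct sum of the complexes $y^F M_F$ over the $r$-dimensional faces $F$. Each $M_F$ is a tensor product of $r$ copies of the complex
$$ \FF^2 \xrightarrow{\,1+\tau\,} \FF^2 \xrightarrow{\,1+\tau\,} \FF^2 \longrightarrow \cdots, $$
where $\tau$ exchanges the two coordinates. Its cohomology is thus one-dimensional, spanned by the constant function $1$. Hence the cohomology of $y^F M_F$ is spanned by the class of $u_F$. The inclusion of the cellular cochain complex is a quasi-isomorphism on every quotient of a finite filtration, so it is a quasi-isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonn}]
Let $d = \dim(\KR)$. By (\ref{eq:entries}) we have $h^{(c)}_{d+1} = 2^d \beta_d(\KR) \ge 0$ and $h^{(c)}_1 \ge 0$, so we may assume that $d \ge 2$.

Let $\theta_i = \sum_H a_{H,i}\,y_H$ for $1 \le i \le d$, with coefficients algebraically independent over $\kk$. The edges of a face through a vertex $v$ lie in distinct hyperplanes. Hence the $\theta_i$ act on each $\FF[\link_\KR(v)]$ as a linear system of parameters, and they form a regular sequence on $M$.

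Set $M_r = M/(\theta_1,\dots,\theta_r)M$. The short exact sequence of complexes given by multiplication with $\theta_r$ on $M_{r-1}$ yields exact sequences
$$ H^{i-1}(M_{r-1}) \to H^i(M_{r-1}) \to H^i(M_r) \to H^i(M_{r-1}) \to H^{i+1}(M_{r-1}). $$
By Proposition \ref{prop:cohom}, $H^0(M)$ is one-dimensional and $H^i(M) = 0$ for $0<i<d$. Induction on $r$ now gives $\dim H^0(M_r) = 2^r$ and $H^i(M_r) = 0$ for $0<i<d$.

Let $A = M_d$. Its degree $i$ part $A^i$ has dimension $h^{(sc)}_i$ by (\ref{eq:hetyei}). Let $Z^i$ be the kernel of $D$ on $A^i$. We have shown that $\dim Z^0 = 2^d$ and that $Z^i = DA^{i-1}$ for $0<i<d$. Comparing with (\ref{eq:long}), we conclude that
\begin{equation} \label{eq:interpret}
h^{(c)}_i = \dim Z^i \quad (0 \le i \le d-1), \qquad h^{(c)}_d = \dim DA^{d-1}.
\end{equation}
The last assertion of the theorem follows because $h^{(c)}(C,x) = 2^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unimodal}]
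Keep the previous notation and let $\omega = \sum_H b_H\,y_H$, with further independent coefficients. Distinct edges through a vertex lie in distinct hyperplanes, so Theorem \ref{thm:lef} applies to $\theta_1,\dots,\theta_d,\omega$ in every vertex link. Thus $\omega: A^i \to A^{i+1}$ is injective for $i<d/2$. Since $\omega$ commutes with $D$, it maps $Z^i$ injectively into $Z^{i+1}$. For $d \ge 2$, the condition $i<d/2$ implies $i+1 \le d-1$, and the result follows from (\ref{eq:interpret}).
\end{proof}

\begin{remark} \label{rem:sharp}
The polytopes used in \cite{AKN19} to approach the extreme rays of the conjectured cone of cubical $g$-vectors have boundary complexes which embed in cubes. Hence Theorem \ref{thm:unimodal} determines the closed cone for polytopes with strongly embedded hyperplanes. On the other hand, hyperplanes of cubical polytopes can cross themselves \cite{SZ04}. Our proof then breaks down, because a linear form whose coefficients are constant along hyperplanes cannot separate the two directions of a crossing. \qed
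\end{remark}

\section{The cubical lower bound theorem}
\label{sec:lbt}

This section proves the inequality $h^{(c)}_1 \le h^{(c)}_2$ with no assumption on hyperplanes. As in Kalai's proof of the simplicial lower bound theorem \cite{Kal87}, we bound the solution space of a generic linear system.

\begin{theorem} \label{thm:lbt}
Let $\KR$ be a connected cubical homology manifold without boundary, of dimension $d \ge 3$. Then $h^{(c)}_1(\KR) \le h^{(c)}_2(\KR)$. Equivalently,
\begin{equation} \label{eq:lbt}
2f_1 \ \ge \ (d+2)f_0 - 2^{d+1}.
\end{equation}
\end{theorem}

\begin{proof}
For every ordered pair $(v,w)$ of adjacent vertices choose a vector $a_{vw} \in \RR^{d+1}$, so that all coordinates are algebraically independent over $\QQ$. Consider the linear system
\begin{equation} \label{eq:flex}
g(w) - g(v) \ = \ \langle p_v, a_{vw} \rangle,
\end{equation}
with one equation for each such pair, in unknowns $g(v) \in \RR$ and $p_v \in \RR^{d+1}$. There are $2f_1$ equations and $(d+2)f_0$ unknowns. It therefore suffices to show that the solution space has dimension at most $2^{d+1}$. We say that a solution vanishes at $v$ if $g(v) = 0$ and $p_v = 0$.

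We claim that a solution which vanishes at all vertices of a facet $G$ vanishes at all neighbors of every vertex $v$ of $G$. Identify the neighbors of $v$ with the vertices of $\Delta = \link_\KR(v)$. The equations for the pairs $(v,w)$ give $g(w) = 0$ for every such neighbor $w$. Those for the pairs $(w,v)$ then give
\begin{equation} \label{eq:first}
\langle p_w, a_{wv} \rangle \ = \ 0.
\end{equation}
An edge $\{w,w'\}$ of $\Delta$ corresponds to a square with consecutive vertices $v,w,z,w'$. Computing $g(z)$ from $w$ and from $w'$, we get
\begin{equation} \label{eq:second}
\langle p_w, a_{wz} \rangle \ = \ \langle p_{w'}, a_{w'z} \rangle.
\end{equation}
In addition, $p_w = 0$ for the $d$ neighbors $w$ of $v$ in $G$.

We must show that these conditions force all $p_w$ to be zero. A square is determined by two adjacent sides, so the coefficient vectors in (\ref{eq:first}) and (\ref{eq:second}) belong to distinct ordered pairs. As they are generic, it is enough to find one choice of these vectors for which the only solution is zero.

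Pick generic points $q_w \in \RR^d$ and orient the edges of $\Delta$ arbitrarily. Take
$$ a_{wv} = (0,\dots,0,1), \qquad a_{wz} = a_{w'z} = (q_w - q_{w'},\,0). $$
Then (\ref{eq:first}) says that $p_w \in \RR^d$, and (\ref{eq:second}) becomes the system of Theorem \ref{thm:rigid} for the homology sphere $\Delta$. Hence $p_w = Bq_w + c$, with $B$ skew-symmetric. This affine map vanishes at $d$ affinely independent points, so $B$ has rank at most one. It follows that $B = 0$ and $c = 0$, which proves the claim.

If a facet $G'$ shares a ridge with $G$, then each vertex of $G'$ lies in $G$ or is adjacent to a vertex of $G$. Any two facets of $\KR$ are joined by a sequence of such steps. By the claim, a solution is therefore determined by its values at the vertices of one facet $G$.

These values satisfy the equations (\ref{eq:flex}) for the edges of $G$. Here the $2^d$ numbers $g(v)$ are arbitrary, and each $p_v$ is then subject to $d$ independent conditions in $\RR^{d+1}$. So the solution space has dimension at most $2^d + 2^d = 2^{d+1}$.
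\end{proof}

A \emph{capped} cubical sphere is obtained from the boundary of the $(d+1)$-cube by repeatedly replacing a facet with the Schlegel diagram of a $(d+1)$-cube. Jockusch \cite{Joc93} conjectured that these spheres give the lower bounds for the face numbers of cubical polytopes.

\begin{corollary} \label{cor:jockusch}
For $\KR$ as in Theorem \ref{thm:lbt} and $1 \le k \le d$, the number $f_k$ is bounded below by the affine function of $f_0$ which gives the number of $k$-dimensional faces of a capped cubical $d$-sphere with $f_0$ vertices.
\end{corollary}

\begin{proof}
By the simplicial lower bound theorem \cite{Kal87}, a homology $(d-1)$-sphere with $n$ vertices has at least $\alpha_k n - \gamma_k$ faces of dimension $k-1$, with equality for stacked spheres. Here $\alpha_k > 0$ and $\gamma_k$ depend only on $d$ and $k$. Summing over the vertex links and applying (\ref{eq:lbt}), we get
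$$ 2^k f_k \ \ge \ 2\alpha_k f_1 - \gamma_k f_0 \ \ge \ \alpha_k \left( (d+2)f_0 - 2^{d+1} \right) - \gamma_k f_0. $$
Both inequalities are equalities for capped spheres. Indeed, their vertex links are stacked, (\ref{eq:lbt}) is an equality for the boundary of the cube, and each cap adds $2^d$ vertices and $(d+2)2^{d-1}$ edges.
\end{proof}

\section{Cubical local $h$-vectors}
\label{sec:local}

This section applies the previous results to local $h$-vectors, gives two counterexamples and records what remains open.

\begin{example} \label{ex:schlegel}
Let $\KR$ be the boundary complex of a cubical polytope of dimension $d+1 \ge 4$, and let $\Gamma$ be its Schlegel diagram with respect to a facet $C$. The proper faces of $C$ are not subdivided, so $\ell_C(\Gamma,x) = h^{(sc)}(\KR,x) - 2^d(1+x^d)$ and
$$ \LR_C(\Gamma,x) \ = \ h^{(c)}(\KR,x) - 2^d(1+x^{d+1}). $$
Thus the coefficients of $\LR_C(\Gamma,x)$ satisfy $\LR_1 \le \LR_2$ by Theorem \ref{thm:lbt}. They are unimodal whenever $\KR$ has strongly embedded hyperplanes, by Theorem \ref{thm:unimodal}. \qed
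\end{example}

The counterexamples come from an extension of \cite[Example 3.2 (e)]{Ath12}. Let $G$ be a facet of a cube $C$ of dimension $d \ge 3$, and let $P$ be a piecewise linear cubical $d$-ball. Form $\Gamma = C \cup P$ by identifying $G$ with a facet of $\partial P$. Let $G$ and the interior faces of $P$ have carrier $C$. Let the faces of $\partial P$ not contained in $G$ have carrier $G$, and let every other face be its own carrier.

\begin{proposition} \label{prop:pocket}
For this subdivision,
\begin{equation} \label{eq:pocket}
\ell_C(\Gamma,x) \ = \ h^{(sc)}(P,x) - h^{(sc)}(\partial P,x) + 2^{d-1}(x + x^{d-1}).
\end{equation}
It is locally quasi-geometric if every interior face of $P$ of positive dimension has an interior edge through each of its vertices.
\end{proposition}

\begin{proof}
Only the faces $C$ and $G$ are subdivided. Comparison with the trivial subdivision in (\ref{eq:local}) gives
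$$ \ell_C(\Gamma,x) \ = \ \left( h^{(sc)}(\Gamma,x) - 2^d \right) - \left( h^{(sc)}(\Gamma_G,x) - 2^{d-1} \right). $$
By (\ref{eq:hetyei}), we have $h^{(sc)}(\Gamma,x) = 2^d + h^{(sc)}(P,x) - 2^{d-1}(1-x)$ and $h^{(sc)}(\Gamma_G,x) = h^{(sc)}(\partial P,x) - 2^{d-1}x^{d-1}$. This proves (\ref{eq:pocket}).

The locally quasi-geometric condition is clear for the faces of $C$, and it holds for the interior faces of $P$ by assumption. A face of $\partial P$ whose edges through some vertex all lie in $G$ is itself contained in $G$. Hence every other face of $\partial P$ of positive dimension has an edge with carrier $G$ through each of its vertices.
\end{proof}

\begin{example} \label{ex:nonunimodal}
Take $P$ to be the Schlegel diagram of the $(d+1)$-cube. Then $\Gamma$ is locally quasi-geometric and $h^{(sc)}(P,x) - h^{(sc)}(\partial P,x) = 2^d(1+x+\cdots+x^d)$. For $d=3$ the long cubical local $h$-vector is $(0,8,4,8,0)$, and for $d=4$ the short one is $(16,24,16,24,16)$. So Questions 6.9 and 4.4 of \cite{Ath12}, on the unimodality of these vectors, have negative answers. This is a cubical version of \cite[Example 3.4]{Ath12b}. \qed
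\end{example}

\begin{example} \label{ex:projective}
Let $d \ge 5$ be odd and let $B$ be the boundary of $[-2,2]^d$, tiled by unit cubes. Take $P$ to be the quotient of $B \times [-1,1]$ by $(b,t) \mapsto (-b,-t)$, where $[-1,1]$ is a single edge. This is a cubical manifold with boundary $B$. It retracts onto the real projective space of even dimension $d-1$, so it is a homology ball over $\QQ$, though not a ball.

The construction and Proposition \ref{prop:pocket} still apply, and they give a locally quasi-geometric rational homology subdivision $\Gamma$ of $C$. The link of each vertex in $P$ is a cone over its link in $\partial P$. Hence $h^{(sc)}(P,x) = h^{(sc)}(\partial P,x)$ and
$$ \LR_C(\Gamma,x) \ = \ 2^{d-1}(x^2 - x^3 + x^4 - \cdots + x^{d-1}). $$
Question 6.8 of \cite{Ath12} asks whether $\LR_C(\Gamma,x) \ge 0$ for locally quasi-geometric subdivisions. This example is not a counterexample to it, since $\Gamma$ is not a ball. It shows that an affirmative answer cannot follow from an argument which uses only rational homology. \qed
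\end{example}

Question 6.8 of \cite{Ath12} thus remains open, as does Question 6.10. Theorems \ref{thm:nonn} and \ref{thm:unimodal} lead to the following problem, which for spheres contains the full cubical generalized lower bound conjecture.

\begin{question} \label{que:hyperplanes}
Can the assumptions on hyperplanes be removed from Theorems \ref{thm:nonn} and \ref{thm:unimodal}?
\end{question}

\end{document}
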